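\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\VF}{\mathrm{VF}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\res}{res}

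\begin{document}
\title[The motivic volume of interpretable sets]{The motivic volume of interpretable sets in algebraically closed valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a motivic volume on the Grothendieck ring of all sets interpretable in an algebraically closed valued field, with no restriction on the characteristic or the residue characteristic. It takes values in the localized Grothendieck ring of varieties over the residue field, modulo universal homeomorphisms, and it extends the nearby fibre of a semistable degeneration. In particular, interpretable sets have an integer-valued Euler characteristic. In residue characteristic zero, a variant applies to fields with analytic structure, where the geometric sorts do not eliminate imaginaries.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Grothendieck ring of a first-order structure records what cutting and pasting can say about its definable sets. For valued fields it may collapse: Cluckers and Haskell \cite{CH} found a definable bijection between $\mathbf{Z}_p$ and $\mathbf{Z}_p$ minus a point. Algebraically closed valued fields behave better. In residue characteristic zero, Hrushovski and Kazhdan \cite{HK} computed the Grothendieck ring of semi-algebraic sets. They deduced a homomorphism to the Grothendieck ring of varieties over the residue field, now called the \emph{motivic volume}. It computes nearby fibres \cite{NP}, which are the invariants behind the specialization of stable rationality \cite{NS}.

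Two restrictions are built into this construction. The first concerns the residue characteristic. The theory rests on the fact that a finite cover of the line splits over every open ball avoiding a suitable finite set. In residue characteristic $p$, a Kummer or Artin--Schreier cover can stay connected over every residue disc. Extensions of the theory, such as the recent one of Stout and Vermeulen \cite{SV}, rely on Hensel minimality. For algebraically closed fields of residue characteristic $p$ there are cohomological invariants: the $\ell$-adic cohomology of semi-algebraic sets, studied by Martin \cite{Martin}, and the rigid analytic motives of Ayoub \cite{Ayoub}, which Forey \cite{Forey} compared with the volume in residue characteristic zero.

The second restriction concerns quotients. The set of closed balls of a given radius, or the set of lattices in $K^n$, is not semi-algebraic. It is \emph{interpretable}, that is, a quotient of a semi-algebraic set by a semi-algebraic equivalence relation. Such sets were classified by Haskell, Hrushovski and Macpherson \cite{HHM}. As far as we know, in positive residue characteristic it was open whether they have any non-zero additive invariant.

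Our aim is to remove both restrictions. Let $K$ be an algebraically closed field with a non-trivial valuation, and let $k$ be its residue field. Write $\Int(K)$ for the Grothendieck ring of sets interpretable over $K$. Write $\mathbf{K}(k)$ for the Grothendieck ring of constructible sets over $k$ up to definable bijection, which is the Grothendieck ring of varieties modulo universal homeomorphisms. Let $\LL$ be the class of the affine line. Let $\chi'$ be the bounded Euler characteristic of semilinear sets, which is $1$ on a point and $0$ on a half-open interval or an open ray.

\begin{theorem}\label{main}
There is a surjective ring homomorphism
\[ \Vol : \Int(K)\longrightarrow \mathbf{K}(k)[\LL^{-1}] \]
with the following properties.
\begin{enumerate}
\item[(a)] A $k$-variety $V$ has volume $[V]$. A semilinear subset $P$ of a power of the value group has volume $\chi'(P)$.
\item[(b)] Let $Y$ be interpretable and let $X\subset Y\times K$ be definable. If all fibres of $X\to Y$ are open balls, then $\Vol(X)=\Vol(Y)$. If they are all closed balls, then $\Vol(X)=\LL\Vol(Y)$.
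\item[(c)] Let $\mathcal{X}$ be a proper strictly semistable scheme over the valuation ring of $K$. Let $E_i$ be the components of its special fibre, and let $E_J^\circ$ be the set of points lying on $E_i$ exactly for $i\in J$. Then
\[ \Vol(\mathcal{X}_K)=\sum_{J\neq\emptyset}(1-\LL)^{|J|-1}[E_J^\circ]. \]
\end{enumerate}
\end{theorem}

Composing with the $\ell$-adic Euler characteristic, which sends $\LL$ to $1$, gives the following.

\begin{corollary}
There is a ring homomorphism $\Int(K)\to\mathbf{Z}$. In particular, no set interpretable in an algebraically closed valued field is in definable bijection with the complement of a non-empty finite subset of itself.
\end{corollary}

The construction integrates one variable at a time. It follows a principle familiar from rigid analytic motives, namely that an open disc counts as a point. By the semistable reduction theorem, a wild cover of the line is still a union of open discs away from a finite set, and we collapse these discs. Fibrations in curves are used in a similar way by Hrushovski and Loeser \cite{HL}.

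The difficulty is to show that the result does not depend on the order of the variables. One might expect this to require resolution of singularities, but it turns out to be formal. The difference between two iterated integrals is a measure on the line which vanishes on points. Its averages over balls satisfy a Volterra equation on the value group, and this equation has only the zero solution once $\LL$ is inverted (Proposition \ref{volterra}).

The method also gives a result in residue characteristic zero. The $V$-minimal theories of \cite{HK} include the rigid subanalytic structures, which have interpretable sets beyond those of the pure valued field \cite{HHM3}.

\begin{theorem}\label{vmin}
Let $K$ be a model of a $V$-minimal theory. There is a ring homomorphism from the Grothendieck ring of all sets interpretable over $K$ in this theory to $\mathbf{K}(k)[\LL^{-1},(\LL-1)^{-1}]$ which satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}.
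\end{theorem}

The target ring has characteristic zero, as the virtual Poincar\'e polynomial shows.

\begin{remark}
The two modifications of the ring of varieties in Theorem \ref{main} are forced. Universal homeomorphisms are definable bijections. By (b), the set of closed balls of a fixed radius inside an open ball has a volume inverse to $\LL$.

In residue characteristic $p$, an integer-valued Euler characteristic cannot be multiplicative along all finite maps of constant degree (compare \cite{KS}). Indeed, $x\mapsto x^p-x$ would give $\chi(k)=0$, and $x\mapsto x^\ell$ would give $\chi(k^\times)=0$.
\end{remark}

\begin{remark}
We do not determine the kernel of $\Vol$. Nor do we treat analytic structures in positive residue characteristic.
\end{remark}

\emph{Plan of the paper.} Section \ref{reduced} introduces the rings in which integrals take their values. Integration in one variable is constructed in Section \ref{onevar}, and Fubini's theorem is proved in Section \ref{fubini}. The volume is defined in Section \ref{volume}. Section \ref{relation} proves the nearby fibre formula and Theorem \ref{vmin}.

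\medskip

\emph{Conventions and notation.} We work in a large saturated algebraically closed valued field $\VF$. It has valuation $v$, valuation ring $\OO$, maximal ideal $\mm$, residue field $\kk$ and value group $\Gamma\neq0$. We put $\RV=\VF^\times/(1+\mm)\cup\{0\}$, with projection $\rv$. From now on \emph{definable} means interpretable, and $\dcl$ and $\acl$ include imaginary elements. Radii lie in $\Gamma$, and $B(b,r)=\{y: v(y-b)>r\}$. For a closed ball $\gamma$, the set $\res(\gamma)$ of its maximal open balls is an affine line over $\kk$.

We use two standard consequences of quantifier elimination, valid in all characteristics \cite{HHM,HK,Yin}.
\begin{enumerate}
\item[(M1)] Let $V$ be an affine variety over a subfield $L\subset\VF$. Every subset of $V\times\RV^m$ definable over $L\cup\RV$ is the preimage of a definable subset of $\RV^{n+m}$ under a map $(c,\xi)\mapsto(\rv f_1(c),\dots,\rv f_n(c),\xi)$ with $f_i\in L[V]$. In particular $\VF\cap\acl(L\cup\RV)=L^{\alg}$.
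\item[(M2)] Let $L$ be algebraically closed. The $L$-definable subsets of $\kk^m$ are the constructible sets over the residue field of $L$. Those of $\Gamma^m$ are the semilinear sets over $v(L^\times)$. Every definable map $\kk^m\to\Gamma$ has finite image.
\end{enumerate}

\section{Reduced sets and constructible functions}\label{reduced}

In this section we define the coefficients of the theory. They have to be defined over the parameters of an arbitrary fibre, and so over fields which are not algebraically closed.

\begin{definition}
For a small set of parameters $A$, put
\[ L_A=\VF\cap\dcl(A),\qquad R(A)=\dcl(L_A^{\alg}\cup\RV). \]
We call $A$ a \emph{base} if $A\subset R(A)$. An $A$-definable set is \emph{reduced} over $A$ if it is contained in $R(A)$.
\end{definition}

The field $L_A$ is perfect, and every subfield of $\VF$ is a base. Let $A$ be a base. If $a\in R(A)$, then $Aa$ is a base and $R(Aa)=R(A)$. If $x\in\VF$, then $Ax$ is a base and $L_{Ax}^{\alg}=L_A(x)^{\alg}$. Both statements follow from (M1). By compactness, a set is reduced if and only if it is the image of an $A$-definable partial map on $F\times\RV^m$, where $F\subset\VF^n$ is a finite $A$-definable set.

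\begin{definition}
Let $\KK_A$ be the abelian group generated by the reduced sets over $A$, with the following relations. All data in them are $A$-definable.
\begin{enumerate}
\item[(R0)] $[X]=[Y]$ if there is a bijection $X\to Y$, and $[X\sqcup Y]=[X]+[Y]$.
\item[(R1)] $[E]=[B\times\kk]$ if $E\to B$ is a family of affine lines over $\kk$.
\item[(R2)] $[E]=0$ if $E\subset B\times\Gamma$ and every fibre has the form $[r,s)$ or $(r,+\infty)$.
\end{enumerate}
Cartesian product makes $\KK_A$ a ring. We put $\LL=[\kk]$ and $\MM_A=\KK_A[\LL^{-1}]$.
\end{definition}

An extension of bases $A\subset A'$ induces a homomorphism $\MM_A\to\MM_{A'}$, which we omit from the notation. For $r<s$ in $\Gamma$ we have
\begin{equation}\label{basic}
[(r,s)]=-1,\qquad [\{\xi\in\RV: v(\xi)=r\}]=\LL-1 .
\end{equation}

A \emph{parameter set} over $A$ is an $A$-definable set $S\subset\VF^n\times X$ with $X$ reduced. Then $As$ is a base for every $s\in S$. A \emph{family} over $S$ is an $A$-definable map $W\to S$ such that each fibre $W_s$ is reduced over $As$. A \emph{constructible function} on $S$ is a function of the form
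\[ s\longmapsto \LL^{-N}\bigl([W_s]-[W'_s]\bigr)\in\MM_{As}, \]
where $W$ and $W'$ are families.

\begin{lemma}\label{compact}
Suppose that $[W_s]=[W'_s]$ in $\MM_{As}$ for all $s\in S$. Then, for some $N$, the difference $[W\times\kk^N]-[W'\times\kk^N]$ is an integral combination of relations \textup{(R0)--(R2)} between families over $S$.
\end{lemma}

\begin{proof}
For a given $s$, the equality is witnessed by an exponent $N$, finitely many $As$-definable sets, parametrizations showing that these sets are reduced, and finitely many relations. That given formulas define such a witness is a first-order condition on $s$. By compactness, $S$ has a finite definable partition with one witness on each piece. We add up the relations over the pieces.
\end{proof}

If $X$ is reduced, so is the total space of a family $W\to X$. By the lemma, the rule $\sum_{\xi\in X}[W_\xi]=[W]$ defines the \emph{sum} of a constructible function over $X$. Sums are $\MM_A$-linear and commute with extension of the base. They can be computed along the fibres of a definable map between reduced sets. A sum which depends on further parameters is a constructible function of them.

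Over an algebraically closed field, reduced sets give classes of varieties. The argument is that of \cite[\S\S9--10]{HK}. We use the facts that $\chi'$ is invariant under definable bijections and satisfies Fubini's theorem for piecewise constant functions on semilinear sets.

\begin{proposition}\label{euler}
Let $K\subset\VF$ be algebraically closed and non-trivially valued, with residue field $k$. There is a ring homomorphism $e:\KK_K\to\mathbf{K}(k)$ such that $e(V\times P)=\chi'(P)[V]$ for $V$ constructible and $P$ semilinear.
\end{proposition}

\begin{proof}
Call a set \emph{residual} if it is in definable bijection, over some parameters, with a constructible set. A reduced set $X$ over $K$ is a $K$-definable image of a subset of $(\RV\setminus 0)^m$. By definable choice in $\Gamma$, we may choose for each $x\in X$ the valuation $\delta(x)\in\Gamma^m$ of one of its preimages. The fibres $X_r$ of $\delta$ are residual, by elimination of imaginaries in $\kk$.

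Now let $\delta:X\to\Gamma^m$ be any $K$-definable map with residual fibres. Each $r\in\Gamma^m$ has coordinates in the value group of an algebraically closed extension of $K$ whose residue field is still $k$. By (M2), $X_r$ is in definable bijection with a constructible set over $k$. By compactness there are a finite $K$-definable partition $\Gamma^m=\bigsqcup P_i$ and constructible sets $V_i$ over $k$ with $X_r\simeq V_i$ for $r\in P_i$. Put
\[ e(X)=\sum_i\chi'(P_i)[V_i]. \]
A second map $\delta'$ takes finitely many values on each $X_r$. So, by Fubini's theorem for $\chi'$, the maps $\delta$ and $(\delta,\delta')$ give the same result. Hence $e$ is well defined. It is multiplicative and respects (R0).

For (R2), choose $\delta$ on $B$ so that it includes the endpoints of the intervals, add the coordinate in $\Gamma$, and apply Fubini's theorem. For (R1), choose $\delta$ on $B$. Every definable map from $E_r$ to $\Gamma$ has finite image, so $E_r$ is residual. A definable family of affine lines over a constructible set is piecewise trivial, by Hilbert's Theorem 90. So $[E_r]=\LL[B_r]$.
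\end{proof}

\section{Integration in one variable}\label{onevar}

We first recall some facts about curves. Let $C$ be a smooth projective curve over $\VF$, not necessarily connected. A \emph{disc} of $C$ is the set of points specializing to a given smooth closed point of the special fibre of some model over $\OO$. The henselian local ring at such a point is $\OO[t]^h$, and $t$ identifies the disc with $\mm$.

By Weierstrass preparation, a non-zero element of $\OO[t]^h$ is the product of a constant, a unit, and a monic polynomial with roots in $\mm$. It follows that the balls of a disc, their radii, and the affine lines $\res(\gamma)$ do not depend on $t$. The disc itself counts as an open ball of radius $0$. Preparation also gives the following.
\begin{enumerate}
\item[(C1)] If a rational function $f$ has no zero or pole on a disc, then $\rv f$ is constant there.
\item[(C2)] If a non-constant morphism of curves sends a disc into a disc, its image is an open ball.
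\item[(C3)] If a finite group $H$ acts on $C$ and stabilizes a disc $D$, then $D/H$ is a disc of $C/H$. A coordinate is the norm of $t$.
\end{enumerate}

Let $\Sigma\subset C$ be finite, with at least three points on each component, and suppose that $(C,\Sigma)$ is defined over $L^{\alg}$. We use the stable reduction theorem in the following form; see \cite{BL}, and \cite{Temkin} for valuations of arbitrary rank.
\begin{enumerate}
\item[(C4)] The set $C\setminus\Sigma$ is the disjoint union of its maximal discs, which we call \emph{$\Sigma$-discs}. They are the fibres of an $L^{\alg}$-definable map to some $\RV^m$.
\end{enumerate}
This map records the specialization of a point on the stable marked model. When the specialization is a node or a marked point, it also records $\rv$ of a local parameter.

Fix a base $A$ and put $L=L_A$.

\begin{lemma}\label{constancy}
Let $C$ be defined over $L$, and let $Z\subset C\times\RV^m$ be definable over $L^{\alg}\cup\RV$. For every sufficiently large finite $\Sigma\subset C(L^{\alg})$, the fibre $Z_c$ is constant on each $\Sigma$-disc.
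\end{lemma}

\begin{proof}
Apply (M1) on a dense affine open subset. Put its complement, and the zeros of the non-zero $f_i$, into $\Sigma$. Then use (C1).
\end{proof}

By applying the lemma to a graph, we can also make a definable map to a reduced set constant on $\Sigma$-discs.

\begin{definition}
Let $W\to\VF$ be a family. A \emph{presentation} of $W$ consists of:
\begin{itemize}
\item a finite morphism $C\to\PP^1$ of smooth projective curves over $L$;
\item a finite group $G$ of automorphisms of $C$ over $\PP^1$, defined over $L$ and transitive on the fibres;
\item an $A$-definable partial map $q:C\times\RV^m\to W$ over $\PP^1$, whose image contains all but finitely many fibres of $W$.
\end{itemize}
\end{definition}

Any two pairs $(C_i,G_i)$ are dominated by a third, namely the normalization of the reduced fibre product with the group $G_1\times G_2$.

Presentations exist. Suppose that $w\in W$ lies over $x\notin L^{\alg}$. Then $w$ is definable from an element of some $\RV^m$ and a finite normal extension of $L(x)$. This extension is the function field of a curve $C$, so $w$ lies in the image of a partial map $q$ as above. By compactness, $W$ is covered by finitely many such images and finitely many fibres over points of $L^{\alg}$. We pass to a common curve, and use extra coordinates in $\RV$ to label the different maps.

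Given a presentation, choose a finite $L$-definable set $\Sigma_0\subset\PP^1$ which contains $\infty$ and the points under the omitted fibres. Let $\Sigma$ be its preimage in $C$. By Lemma \ref{constancy}, we may take $\Sigma_0$ so large that, for each $g\in G$, the set
\[ \{(\xi,\xi') : q(c,\xi)\text{ and }q(gc,\xi')\text{ are defined and equal}\} \]
is constant as $c$ runs through any $\Sigma$-disc $D$. We then call the non-empty sets $q(D\times\{\xi\})$ the \emph{sheets}.

Two sheets which meet are equal, since an equality $q(c,\xi)=q(gc,\xi')$ at one point of $D$ holds on all of $D$. For the same reason, $q(\cdot,\xi)$ identifies its sheet with $D/H$, where
\[ H=\{g\in G : gD=D\text{ and }q(gc,\xi)=q(c,\xi)\text{ for all }c\in D\}. \]
So a sheet is a disc, by (C3). Its balls, radii and affine lines do not depend on the pair $(D,\xi)$ used to describe it. They are therefore definable over $A$ and the sheet.

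A \emph{stratification} of $W$ is a partition obtained in this way. Its parts are the sheets and the individual points of $W$ over $\Sigma_0$. By (C4), the set $X$ of parts is reduced. We want to show that $[X]$ depends only on $W$. The next lemma is the basic computation.

\begin{lemma}\label{partition}
Let $D$ be an $A$-definable set in definable bijection with a disc, and suppose that its balls, radii and affine lines are $A$-definable. Let $\pi:D\to X$ be an $A$-definable surjection onto a reduced set, whose fibres are points or open balls. Then $[X]=1$.
\end{lemma}

\begin{proof}
Let $P$ be the set of fibres which are points. Let $T$ be the set of closed balls of $D$ not contained in a fibre, and let $T'$ be the set of such open balls.

Apply Lemma \ref{constancy} over a base which defines a bijection $D\simeq\mm$. We find a finite subset of $D$ which contains $P$ and meets every ball of $T$. So $T$ is a finite tree. Each of its branches either ends at a closed ball or goes down to a point of $P$. A ball of $T$ is determined by any fibre which is a maximal open ball in it. A ball of $T'$ is determined by its radius and by a ball of $T$ inside it. So $T$ and $T'$ are reduced.

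The open balls which are fibres or belong to $T'$ are exactly $D$ and the elements of the lines $\res(\gamma)$ for $\gamma\in T$. By (R1),
\[ [X]-[P]+[T']=1+\LL[T]. \]
Let $r_1<\dots<r_n$ be the radii of the branch points and ends of $T$, and put $r_0=0$. Let $T_i$ be the finite set of balls of $T$ of radius $r_i$. Sorting balls by their radius gives $A$-definable bijections
\begin{align*}
T&\simeq\bigsqcup_i\bigl(T_i\times(r_{i-1},r_i]\bigr)\ \sqcup\ \bigl(P\times(r_n,+\infty)\bigr),\\
T'&\simeq\bigsqcup_i\bigl(T_i\times[r_{i-1},r_i)\bigr)\ \sqcup\ \bigl(P\times[r_n,+\infty)\bigr).
\end{align*}
By (R2), $[T]=0$ and $[T']=[P]$.
\end{proof}

\begin{proposition}\label{integral}
The rule $\int[W_x]\,dx=[X]$, where $X$ is the set of parts of a stratification, defines an $\MM_A$-linear map from constructible functions on $\VF$ to $\MM_A$. It has the following properties.
\begin{enumerate}
\item[(I1)] It commutes with extension of the base. If $f(s,x)$ is constructible on $S\times\VF$, then $s\mapsto\int f(s,x)\,dx$ is constructible on $S$.
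\item[(I2)] If $Y$ is reduced and $f$ is constructible on $Y\times\VF$, then
\[ \int\sum_{\eta\in Y}f(\eta,x)\,dx=\sum_{\eta\in Y}\int f(\eta,x)\,dx. \]
\item[(I3)] For $c\in L_A$, we have $\int f(x+c)\,dx=\int f(x)\,dx$.
\item[(I4)] An $A$-definable point or open ball has integral $1$. An $A$-definable closed ball has integral $\LL$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: independence of the stratification.} Let $X_1$ and $X_2$ come from presentations $(C_i,G_i,q_i)$. Pull back $q_1$ and $q_2$ to a common curve $C$ with group $G$. Choose $\Sigma_0$ containing the two given finite sets, and large enough for both pulled-back presentations. We also require that the relations $q_1(c,\xi)=q_2(gc,\xi')$ be constant on $\Sigma$-discs, and that each $\Sigma$-disc map into one of the chosen discs of $C_i$.

The two pulled-back presentations then have the same sheets. Let $X$ be their common set of parts. By (C2), each new sheet is an open ball in a sheet of $X_i$. By Lemma \ref{partition}, every fibre of $X\to X_i$ has class $1$. Summing over $X_i$ gives $[X]=[X_i]$ in $\MM_A$.

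\emph{Step 2: the relations.} By Lemma \ref{compact}, we must check (R0)--(R2) for families over $\VF$. Relation (R0) is clear. For (R2), stratify $B$ so that the endpoints of the intervals are constant on sheets. The products of these sheets with points of $\Gamma$ are the sheets of a stratification of $E$. Its set of parts is again of type (R2).

For (R1), take a presentation $(q_0,q_1)$ of the family of pairs of distinct points in a fibre of $E\to B$. It induces a presentation $q$ of $B$, and a presentation of $E$ given by
\[ q_E(c,\xi,\lambda)=(1-\lambda)q_0(c,\xi)+\lambda q_1(c,\xi),\qquad\lambda\in\kk. \]
Take $\Sigma_0$ large enough for both. The sheets of $E$ over the sheet $q(D\times\{\xi\})=D/H$ are the sets $q_E(D\times\{(\xi,\lambda)\})$. For $h\in H$, the equation $q_E(c,\xi,\lambda)=q_E(hc,\xi,\lambda')$ defines an affine map $\lambda\mapsto\lambda'$ which does not depend on $c\in D$. So these sheets are parametrized by $\kk/H$. This quotient of an affine line by a finite group is an affine line, and its structure does not depend on $(D,\xi)$. Thus the parts of $E$ form a family of affine lines over the parts of $B$, and (R1) is respected. Taking $E=B\times\kk$ shows that the construction commutes with multiplication by $\LL$.

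\emph{Step 3: the properties.} A stratification remains one over a larger base. It is specified by the equations of $C$, $G$ and $\Sigma_0$, a formula for $q$, and the equations of a stable marked model. The conditions on these data are first-order, and the partition does not depend on the equations chosen for the model. By compactness, a family over $S\times\VF$ therefore has a definable partition which is a stratification over $As$ for each $s\in S$. This proves (I1).

For (I2), view a family over $Y\times\VF$ as a family over $\VF$. Stratify it so that the map to $Y$ is constant on sheets. The parts over $\eta\in Y$ form a stratification over $A\eta$ of the corresponding fibre. Taking $f$ independent of $\eta$ in (I2) gives linearity.

Property (I3) follows by translating a presentation. In (I4) the case of a point is clear, and that of an open ball is Lemma \ref{partition}. An $A$-definable closed ball $\gamma$ meets $L^{\alg}$, by Lemma \ref{constancy}. So $\res(\gamma)$ is reduced, and we conclude by (I2) and (R1).
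\end{proof}

\begin{corollary}\label{naming}
Let $\beta$ be an $A$-definable open ball and let $a\in\MM_A$. If $a$ vanishes in $\MM_{Ac}$ for every $c\in\beta$, then $a=0$.
\end{corollary}

\begin{proof}
The constructible function $a\mathbf{1}_\beta$ is zero, and its integral is $a$.
\end{proof}

\section{Fubini's theorem}\label{fubini}

In this section we use only the properties (I1)--(I4).

\begin{definition}
A \emph{measure} over $A$ assigns an element $\mu(Y)\in\MM_{A'}$ to each base $A'\supset A$ and each $A'$-definable set $Y\subset\VF$. It is required to commute with extension of the base and to be a constructible function in definable families. It must also satisfy
\[ \mu(Y)=\sum_{\xi\in X}\mu(Y_\xi) \]
for every $A'$-definable map from $Y$ to a reduced set $X$.
\end{definition}

\begin{proposition}\label{volterra}
A measure which vanishes on points is zero.
\end{proposition}

\begin{proof}
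By Lemma \ref{constancy}, a definable subset of $\VF$ is a disjoint union of points and open balls, indexed by a reduced set. So it is enough to show that $\mu(\beta)=0$ for an open ball $\beta$. Enlarging $A$, we may assume that $\beta$ is $A$-definable. Let $r_0$ be its radius. For $r\ge r_0$ put
\[ F(r)=\int_\beta\mu\bigl(B(b,r)\bigr)\,db\in\MM_{Ar}. \]
This is a constructible function of $r$. Since $B(b,r_0)=\beta$ for $b\in\beta$, we have $F(r_0)=\mu(\beta)$.

For non-zero $\xi\in\RV$, write $b+\xi$ for the open ball $b+\rv^{-1}(\xi)$. Partition $B(b,r)$ according to the value of $\rv(y-b)$. As $\mu(\{b\})=0$, we get
\begin{equation}\label{decomp}
\mu\bigl(B(b,r)\bigr)=\sum_{\xi\neq0,\ v(\xi)>r}\mu(b+\xi).
\end{equation}
We claim that, for $s=v(\xi)>r_0$,
\begin{equation}\label{shift}
\int_\beta\mu(b+\xi)\,db=F(s)\qquad\text{in }\MM_{A\xi}.
\end{equation}
The set $\rv^{-1}(\xi)$ is an open ball. By Corollary \ref{naming}, it suffices to check \eqref{shift} after adding any one of its points $c$ to the base. Then $b+\xi=B(b+c,s)$ and $\beta+c=\beta$, so the claim follows from (I3).

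Now integrate \eqref{decomp} over $b\in\beta$. By (I2), \eqref{shift} and \eqref{basic},
\[ F(r)=(\LL-1)\,G(r),\qquad\text{where } G(r)=\sum_{s>r}F(s). \]
Substitute this identity into the definition of $G$ and exchange the two sums:
\[ G(r)=(\LL-1)\sum_{s>r}\,\sum_{t>s}F(t)=(\LL-1)\sum_{t>r}[(r,t)]\,F(t)=-(\LL-1)\,G(r). \]
So $\LL\,G(r)=0$. As $\LL$ is invertible, $G=0$ and hence $F=0$. In particular $\mu(\beta)=F(r_0)=0$.
\end{proof}

\begin{theorem}\label{fubinithm}
For every constructible function $f$ on $\VF^2$,
\[ \int\!\!\int f(x,y)\,dy\,dx=\int\!\!\int f(x,y)\,dx\,dy. \]
\end{theorem}

\begin{proof}
For $Y\subset\VF$, let $\mu(Y)$ be the difference between the two iterated integrals of $\mathbf{1}_Y(y)f(x,y)$. By (I1) and (I2), $\mu$ is a measure. For $Y=\{c\}$, both integrals equal $\int f(x,c)\,dx$. So $\mu=0$ by Proposition \ref{volterra}, and we take $Y=\VF$.
\end{proof}

\begin{remark}
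The same proposition characterizes the integral without any reference to curves. Let $\int'$ be another operation which satisfies (I1) and (I2), and which sends a function supported at one point $c$ to its value at $c$. Then $Y\mapsto\int'\mathbf{1}_Yf-\int\mathbf{1}_Yf$ is a measure vanishing on points. Hence $\int'=\int$.
\end{remark}

\section{Construction of the volume}\label{volume}

Let $f$ be a constructible function on a parameter set $S\subset\VF^n\times X$. We define $\int_Sf$ by extending $f$ by zero, integrating over the $n$ variables, and summing over $X$. By (I2) and Theorem \ref{fubinithm}, the order of these operations does not matter. It remains to pass to quotients. We divide by the volume of the fibres, as one does for special groups in the Grothendieck ring of stacks \cite{BD}.

\begin{definition}
Let $X$ be any $A$-definable set. A \emph{weighted cover} of $X$ consists of an $A$-definable map $p:S\to X$ from a parameter set, and a constructible function $h$ on $S$. We require that
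\[ \int_{p^{-1}(x)}h=1\quad\text{in }\MM_{A'} \]
for every base $A'\supset A$ and every $A'$-definable point $x\in X$.
\end{definition}

Weighted covers pass to definable subsets, products and finite disjoint unions. The identity of a parameter set, with weight $1$, is a weighted cover.

\begin{proposition}\label{covers}
Every $A$-definable set has a weighted cover.
\end{proposition}

\begin{proof}
Let $S_n$ be the set of $\OO$-lattices $\Lambda\subset\VF^n$. Let $T_n$ be the set of pairs $(\Lambda,\bar w)$ with $\bar w\in\Lambda/\mm\Lambda$. The main theorem of \cite{HHM} says that every $A$-definable set is a finite disjoint union of sets which embed $A$-definably in products of the sets $\VF$, $S_n$ and $T_n$. So we need only treat $S_n$ and $T_n$.

A definable coset of a lattice $\Lambda\subset\VF^m$ has integral $\LL^m$. Indeed, it projects onto a coset of a lattice in $\VF^{m-1}$, with closed balls as fibres. In the same way, a definable coset of $\mm\Lambda$ has integral $1$. This holds even if the coset has no definable point.

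Let $U_n$ be the set of upper unitriangular matrices. Send $(r,u)\in\Gamma^n\times U_n$ to the lattice
\[ \Lambda=\sum_j\{a\in\VF: v(a)\ge r_j\}\,u_j, \]
where the $u_j$ are the columns of $u$. Every lattice has a triangular basis, so this map is surjective. The lattice determines $r$. The columns $u_j$ then vary independently, each in a coset of a lattice in $\VF^{j-1}$. So the constant weight $\LL^{-n(n-1)/2}$ gives a weighted cover of $S_n$. For $T_n$, we add a representative $w\in\Lambda$ of $\bar w$ and keep the same weight.
\end{proof}

\begin{theorem}\label{general}
Let $A$ be a base, for example any valued subfield of $\VF$. The element
\[ \Vol_A(X)=\int_Sh\in\MM_A \]
does not depend on the weighted cover $(S,h)$ of $X$. It defines a ring homomorphism on the Grothendieck ring of all $A$-definable sets, and $\Vol_A(X)=[X]$ when $X$ is reduced.
\end{theorem}

\begin{proof}
Let $(S',h')$ be another weighted cover. The fibre product $S\times_XS'$ is a parameter set. Integrate $h(s)h'(s')$ over it, first in the variable $s'$. Since $p(s)$ is definable over the base $As$, the result is $\int_Sh$. The other order gives $\int_{S'}h'$.

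This also proves invariance under definable bijections, since a bijection transports weighted covers. Additivity and multiplicativity follow by restricting covers and taking their products. For the last assertion, use the identity cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, except \textup{(c)}]
Put $\Vol=e\circ\Vol_K$, with $e$ as in Proposition \ref{euler}. Property (a) follows from that proposition.

For (b), let $(S,h)$ be a weighted cover of $Y$. Then $S\times_YX\subset S\times\VF$, with the same weight, is a weighted cover of $X$. We integrate over the last variable first and use (I4).

Finally, choose $\pi\in K^\times$ with $v(\pi)>0$. By (b), the quotient $\mm/\pi\OO$ has volume $\LL^{-1}$. Together with (a), this gives surjectivity.
\end{proof}

\section{Relation with nearby fibres and with analytic structures}\label{relation}

In this section we prove the nearby fibre formula, and then adapt the construction to $V$-minimal theories.

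\begin{proof}[Proof of Theorem \ref{main}\textup{(c)}]
By properness, $\mathcal{X}(\VF)$ is the disjoint union of the sets of points specializing to the strata $E_J^\circ$. Put $m=|J|-1$. By additivity, we may replace $E_J^\circ$ by a constructible piece $Z$ which lies in a chart \'etale over
\[ \operatorname{Spec}\OO_K[t_0,\dots,t_n]/(t_0\cdots t_m-\pi), \]
with $t_0=\dots=t_m=0$ on $Z$. By Hensel's lemma, the points specializing to $Z$ correspond definably to tuples $(z,t_1,\dots,t_n)$ with $z\in Z$. For $i>m$, the coordinate $t_i$ ranges over the open ball with residue $t_i(z)$. The remaining conditions are
\[ v(t_i)>0\quad(1\le i\le m),\qquad\sum_{i=1}^mv(t_i)<v(\pi). \]
By (b), we may discard $t_i$ for $i>m$, and replace $t_i$ by $\rv t_i$ for $i\le m$. What remains is the product of $Z$ with the preimage in $\RV^m$ of an open $m$-simplex. Its image under $e$ is $(-1)^m(\LL-1)^m[Z]$.
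\end{proof}

In residue characteristic zero, this is the formula satisfied by the Hrushovski--Kazhdan volume \cite{NP}.

\medskip

\emph{Analytic structures.} From now on, definability refers to a $V$-minimal theory, so the residue characteristic is zero. We use the following properties of such theories; see \cite[\S3]{HK} and \cite[\S\S2.5, 2.6, 6.4]{CHR}.
\begin{enumerate}
\item[(V1)] A subset of $\VF$ definable over a set $A$ is a Boolean combination of points and balls algebraic over $A$.
\item[(V2)] A subset of $\RV^m$ definable over a model $K$ is $K$-definable in the pure valued field.
\item[(V3)] For every $A$, we have $L_A^{\alg}\subset\dcl(L_A\cup\RV)$.
\item[(V4)] Lemma \ref{constancy} holds for $C=\PP^1$. In particular $\VF\cap\acl(L_A\cup\RV)=L_A^{\alg}$.
\end{enumerate}

By (V2), the ring $\KK_K$ is the same as for the pure valued field. By (V3), every family over $\VF$ has a presentation with $C=\PP^1$ and $G=1$. If we use only these presentations, (V4) makes Sections \ref{onevar} and \ref{fubini} apply as written. The only missing step is Proposition \ref{covers}, which used elimination of imaginaries. Theorem \ref{vmin} therefore follows from the next statement. Its proof adapts the resolutions of \cite{HHM2} and the coding of finite sets of balls in \cite{HHM}.

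\begin{proposition}
Let $K$ be a model of a $V$-minimal theory. After inverting $\LL-1$, every $K$-definable set $X$ has a weighted cover.
\end{proposition}

\begin{proof}
Call a subset of $\VF$ \emph{simple} if it is a point, a ball, or a sphere $\{y:v(y)=r\}$. Its integral is $1$, $\LL$ or $\LL-1$. A \emph{step} over a $K$-definable set $Y$ is a $K$-definable subset of $Y\times\VF$ whose fibres over $Y$ are all simple. We say that $Y$ is \emph{resolvable} if finitely many steps lead from $Y$ to a set which embeds $K$-definably in some $\VF^N$.

A resolvable set has a weighted cover. Indeed, after adding the coordinates of the embedding as further steps, the top of the tower is identified with a subset of $\VF^n$ by its coordinates. We take as weight the inverse of the product of the integrals of the successive fibres. So it suffices to prove that $X$ is resolvable.

Resolvable sets are stable under subsets, finite unions, definable bijections, and products with $\VF$. If a step over $Y$ is resolvable, so is $Y$. For $x\in X$ and a small set $M\subset\VF$, call the pair $(x,M)$ \emph{bad} if no tuple $(x,c)$, with $c$ a finite tuple from $M$, lies in a resolvable set. Suppose that $X$ is not resolvable. By compactness, there is then a bad pair $(x,\emptyset)$.

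Let $(x,M)$ be bad, and let $B$ be a simple set definable over $KMx$. We claim that $(x,M\cup\{b\})$ is bad for some $b\in B$. Otherwise, compactness gives a tuple $c$ from $M$ and a resolvable set $Z$ containing $\{(x,c)\}\times B$. We may assume that $B=B_{x,c}$ belongs to a $K$-definable family of simple sets. The set of all $(x',c')$ such that $\{(x',c')\}\times B_{x',c'}\subset Z$ is then resolvable and contains $(x,c)$. This contradiction proves the claim.

By iteration, we obtain a bad pair $(x,M)$ such that $M$ meets every simple set definable over $KMx$. In particular $M=\VF\cap\dcl(Mx)$ is a field containing $K$. Moreover, every element of $\Gamma$ algebraic over $Mx$ lies in $v(M^\times)$.

Next, every ball $B_1$ algebraic over $Mx$ meets $M^{\alg}$. Its conjugates $B_1,\dots,B_m$ are disjoint cosets $a_i+I$ of a single $\OO$-module $I$. Put $P=\prod_i(T-a_i)$. Every monic polynomial of degree $m$ can be written uniquely as
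\[ P\cdot\Bigl(1+\sum_i\frac{e_i}{T-a_i}\Bigr). \]
It has one root in each $B_i$ if and only if all the $e_i$ lie in $I$. One direction follows by evaluating at $a_i$, and the other from Hensel's lemma. So the polynomials with one root in each $B_i$ form an $Mx$-definable coset of $\Lambda$ or of $\mm\Lambda$, for some lattice $\Lambda$. Choosing coefficients one at a time, each in a ball, we find such a polynomial over $M$. Its roots lie in $M^{\alg}$.

By (V1), every subset of $\VF$ definable over $\acl(Mx)$ is therefore semi-algebraic over $M^{\alg}$. If it is non-empty, it has a point in $M^{\alg}$. By induction on $n$, a non-empty subset of $\VF^n$ definable over $\acl(Mx)$ also has a point over $M^{\alg}$.

Write $X$ as a quotient of a subset of $\VF^n$. The class $x$ then contains a point $a$ with coordinates in $M^{\alg}$. The conjugates of $a$ over $Mx$ form a finite subset of this class. Symmetric functions code this subset by a tuple in $\VF\cap\dcl(Mx)=M$. Hence $x\in\dcl(M)$. So some $(x,c)$ lies in the graph of a $K$-definable map from a subset of $\VF^N$ to $X$. Such a graph is resolvable, which contradicts the fact that $(x,M)$ is bad.
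\end{proof}

\end{document}
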